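\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thrm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathcal A}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Powers}{Powers}
\DeclareMathOperator{\powers}{powers}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Lagrangian egg-beaters and Hofer's geometry\\ of simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
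Polterovich and Shelukhin conjectured that every closed symplectic manifold carries Hamiltonian diffeomorphisms arbitrarily far, in Hofer's metric, from the autonomous ones, and even from the $k$-th powers. In dimension at least four, the known cases need a large fundamental group. We prove the first statement for every closed symplectic manifold containing two Lagrangian tori, or two odd-dimensional Lagrangian spheres, that cross exactly once, and for every smooth hypersurface of degree at least three in $\C P^{n+1}$, $n\geq2$. We prove the second statement, for all $k\geq2$, for Calabi--Yau hypersurfaces and projective K3 surfaces.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

The barcode of an iterated Hamiltonian diffeomorphism, together with its cyclic symmetry, can show that the diffeomorphism is far from having a root. To use this one must produce long bars. This has been done by means of non-contractible orbits. In the present paper we produce long bars without any use of the fundamental group.

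\subsection{Hofer's distance to $k$-th powers}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. Hofer's metric on $\Ham(M)$ is
\[
d(\phi,\phi')=\inf\int_0^1\osc(K_t-K'_t)\,dt,
\]
where $K,K'$ generate $\phi,\phi'$ and $\osc=\max-\min$. Let $\Aut(M)$ be the set of time-one maps of time-independent Hamiltonians, and $\Powers_k(M)$ the set of $k$-th powers in $\Ham(M)$. Put
\[
\aut(M)=\sup_\phi d(\phi,\Aut(M)),\qquad \powers_k(M)=\sup_\phi d(\phi,\Powers_k(M)).
\]
Clearly $\aut(M)\geq\powers_k(M)$. The conjecture of \cite{PS16,PSS} asserts that for every $M$ one has $\aut(M)=\infty$ (see also \cite[Problem 22]{MS}) and, more strongly, $\powers_k(M)=\infty$ for all $k\geq2$.

The strong form was proved in \cite{PS16} for surfaces of genus at least $4$ and their products with symplectically aspherical manifolds. Products with other manifolds were treated, for suitable $k$, by Zhang \cite{Z1} and by Polterovich, Shelukhin and Stojisavljevi\'c \cite{PSS}. Chor \cite{Ch} settled genus $2$ and $3$. The equality $\aut=\infty$ is due to Khanevsky \cite{Kh} for the torus, and to Polterovich and Shelukhin \cite{PS26} for the two-sphere. Wang \cite{W} proved the strong form for symplectically aspherical manifolds containing two Lagrangian tori that cross once, provided that $\Z^n*\Z^n$ injects into $\pi_1(M)$ and an atoroidality condition holds. To our knowledge, neither form was known for any simply connected manifold of dimension at least four.

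\subsection{Main results}

From now on $n\geq2$.

\begin{defn}
A \emph{crossing pair} in $M$ is a pair of closed connected Lagrangian submanifolds $L_0,L_1$ that meet transversally at exactly one point. A crossing pair of spheres is \emph{symmetric} if some symplectic involution $\rho$ of $M$ preserves each sphere and acts on it as the reflection in an equator.
\end{defn}

The first theorem makes no topological assumption on $M$.

\begin{thrm}\label{thm:aut}
Suppose that $M$ contains a crossing pair of one of the following kinds:
\begin{itemize}
\item[(a)] each $L_i$ is diffeomorphic to a product of odd-dimensional spheres, circles being allowed;
\item[(b)] the pair is a symmetric pair of spheres.
\end{itemize}
Then $\aut(M)=\infty$.
\end{thrm}

\begin{thrm}\label{thm:powers}
Suppose that $c_1(M)$ vanishes on $\pi_2(M)$ and that $M$ contains a crossing pair of spheres. If $n=2$, suppose that the pair is symmetric. Then $\powers_k(M)=\infty$ for every $k\geq2$.
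\end{thrm}

In both cases we construct diffeomorphisms of Hofer norm at most $4\lambda$ whose distance to the set in question is at least a constant times $\lambda$. Crossing pairs are abundant in algebraic geometry, which gives the following.

\begin{thrm}\label{thm:ex}
\begin{itemize}
\item[(i)] Let $M\subset\C P^{n+1}$ be a smooth hypersurface of degree $d\geq3$, with the Fubini--Study form. Then $\aut(M)=\infty$. If $d=n+2$, then $\powers_k(M)=\infty$ for all $k\geq2$.
\item[(ii)] Let $M$ be a K3 surface with a K\"ahler form in a rational class. Then $\powers_k(M)=\infty$ for all $k\geq2$.
\item[(iii)] Let $Y$ be a projective manifold of complex dimension $n+1$ with any K\"ahler form, let $\mathcal L$ be very ample on $Y$, and let $M\in|\mathcal L^d|$ be smooth. Then $\aut(M)=\infty$ if $d\geq9$, or if $d\geq3$ and $n$ is odd. If $d\geq3$, $n\geq3$ and $c_1(M)$ vanishes on $\pi_2(M)$, then $\powers_k(M)=\infty$ for all $k\geq2$.
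\end{itemize}
\end{thrm}

\begin{rem}
We do not prove the conjecture for all manifolds. Our arguments say nothing about projective spaces and quadrics, and for fixed $k$ they need the assumption on $c_1$. Applied to tori, Theorem~\ref{thm:aut} removes all the topological hypotheses of \cite{W}, at the price of the weaker conclusion $\aut(M)=\infty$.
\end{rem}

\subsection{The method}

The obstruction we use is that of \cite{PS16}, in the version for Novikov coefficients due to Zhang \cite{Z1}. Our maps are compositions of Hamiltonian flows supported near Lagrangian submanifolds. They are relatives of the egg-beaters of \cite{PS16} and of the linked twist maps of \cite{W}. When $M$ has spheres of positive area, large action gaps between their orbits do not by themselves give long bars, because actions are defined only modulo periods. Three ingredients overcome this.

First, the action, the index and the homology class of an orbit, all computed in a neighbourhood of the Lagrangians, change along a Floer cylinder in $M$ by at most a constant times its energy. The constant does not depend on the Hamiltonian. Related estimates appear in \cite{Z2,BT}, and the Strip Lemma of \cite{PS26} has a similar purpose.

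Second, the orbits that a cylinder of small energy can still reach all have the same parity, so the differential does not connect them. For even-dimensional spheres the involution supplies the parity.

Third, to control multiplicities we use two spheres whose intersection points have a very wide range of degrees. The lowest Conley--Zehnder indices then isolate finitely many orbits, as a free homotopy class does in \cite{PS16}. The spheres are obtained by iterated Dehn twists, as in \cite{KS}. Such twists were used in Lagrangian Hofer geometry by Dawid \cite{Da}.

\section{Persistence modules}

\subsection{Basics}

Fix a prime $p$ and a primitive $p$-th root of unity $\zeta$. Put $\K=\Q(\zeta)$ and
\[
\Lambda_0=\Big\{\sum a_iT^{e_i}\ \Big|\ a_i\in\K,\ e_i\in\R_{\geq0},\ e_i\to\infty\Big\}.
\]
This is a complete valuation ring. Its maximal ideal is denoted by $\m$, and a bar denotes reduction modulo $\m$.

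By the Smith normal form, a finite free complex over $\Lambda_0$ is a direct sum of copies of $\Lambda_0$ and of complexes $\Lambda_0\xrightarrow{T^\beta}\Lambda_0$. Its homology $V$ is thus a sum of modules $\Lambda_0/T^\beta$ with $\beta\in(0,\infty]$. These numbers $\beta$ are the lengths of the bars in the sense of \cite{UZ}. Write $\nu_\ell(V)$ for the number of bars of length greater than $\ell$. It is the minimal number of generators of $T^\ell V$.

\begin{lem}\label{lem:stab}
If $f:V\to V'$ and $g:V'\to V$ satisfy $gf=T^\Delta$, then $\nu_{\ell+\Delta}(V)\leq\nu_\ell(V')$.
\end{lem}

\begin{proof}
The module $T^{\ell+\Delta}V$ is a quotient of $f(T^\ell V)\subset T^\ell V'$. Over a valuation ring, a finitely generated submodule needs no more generators than the ambient module.
\end{proof}

\subsection{Equivariant version}

\begin{lem}\label{lem:div}
If $V$ has an endomorphism $S$ with $S^{p^i}=\zeta$, then $p^i$ divides $\nu_\ell(V)$ for all $\ell\geq0$.
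\end{lem}

\begin{proof}
The space $T^\ell V/\m T^\ell V$ has dimension $\nu_\ell(V)$ over $\K$. It is a vector space over $\K[x]/(x^{p^i}-\zeta)$, which is a cyclotomic field of degree $p^i$ over $\K$.
\end{proof}

\begin{lem}\label{lem:split}
Let $C$ be a finite free complex with $\bar\partial=0$, and let $R$ be a chain map with $R^p$ homotopic to the identity. There is a chain projector $e_\zeta$, polynomial in $R$, such that $\bar e_\zeta=\frac1p\sum_{i=0}^{p-1}\zeta^{-i}\bar R^i$ and $H(e_\zeta C)$ is the $\zeta$-eigenspace of $R$ on $H(C)$.
\end{lem}

\begin{proof}
Since $\bar\partial=0$, we have $\bar R^p=1$. By Hensel's lemma, the factorization of the characteristic polynomial of $\bar R$ according to its distinct roots lifts to $\Lambda_0$. This splits $C$ into subcomplexes indexed by the $p$-th roots of unity. On the subcomplex with index $\xi$, the map $R-\xi'$ is invertible for all $\xi'\neq\xi$. As $R^p=1$ on homology, $R=\xi$ on the homology of this subcomplex.
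\end{proof}

\section{Floer theory and Hofer's geometry}

\subsection{The obstruction}

Our conventions are $i_{X_K}\omega=-dK$, and $\omega=dv\wedge dq$ on cotangent bundles. Let $K$ be a $1$-periodic Hamiltonian with time-one map $\phi$. Then $K^{(p)}_t=pK_{pt}$ generates $\phi^p$. Assume that $K^{(p)}$ is non-degenerate. Its Floer complex $CF$ is the free $\Lambda_0$-module on the $1$-periodic orbits in all free homotopy classes. A Floer cylinder of energy $e$ is counted with weight $T^e$.

We use the following standard facts. For (F2)--(F4) see \cite{PS16,PSS,Z1} and \cite[Proposition 5.3]{U}. For semipositive $M$, which includes the setting of Theorem~\ref{thm:powers}, classical transversality \cite{HS} suffices. In general one uses virtual techniques \cite{FO,Pa,BX}, as in \cite{Z1}.

\begin{itemize}
\item[(F1)] If a matrix entry of $\partial$ contains $T^e$, then the two orbits are joined by a Floer cylinder of index $1$ and energy $e$, possibly broken and with sphere bubbles. So $\bar\partial=0$, and $\partial$ reverses the sign of $\det(1-d\phi^p)$.

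If $c_1$ vanishes on $\pi_2(M)$, the contractible orbits span a summand graded by the Conley--Zehnder index $\mu$. A minimum of a small Morse function has index $n$, the differential has degree $-1$, and the homology is torsion in degrees below $-n$. All the maps below then preserve this summand and its grading.

\item[(F2)] Loop rotation, followed by continuation in the almost complex structure, is a chain map $R$ with $R^p$ homotopic to the identity. The map $\bar R$ takes $x(t)$ to $\pm x(t+1/p)$. If $p=2$ and $x$ is the double of an orbit $z$ of $K$, the sign is $(-1)^{\mu(x)-\mu(z)}$; see \cite{BM}.

In the same way, a symplectic involution $\rho$ preserving $K$ induces a chain map $P$, which counts cylinders of index $0$ starting at $\rho x$. The map $\bar P$ takes $x$ to $\pm\rho x$. If $x$ lies in the fixed locus, the sign is that of $\det(1-d\phi^p)$ on the normal space. Indeed, $\rho$ acts by $-1$ on the normal part of the Cauchy--Riemann operator whose determinant line orients $x$.

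\item[(F3)] For two such Hamiltonians $K,K'$, continuation gives maps in both directions on homology. They commute with $R$, and both compositions equal $T^\Delta$, where $\Delta=p\int_0^1\osc(K_t-K'_t)\,dt$.

\item[(F4)] If $\phi=\psi^k$ with $\psi\in\Ham(M)$, then $\psi$ induces an automorphism $S$ of $H(CF)$ with $S^k=R$.
\end{itemize}

Let $V$ be the $\zeta$-eigenspace of $R$ on $H(CF)$. In the graded case, $V$ may also denote its part in one fixed degree.

\begin{prop}\label{prop:obs}
If $d(\phi,\Powers_{p^i}(M))<\ell/2p$, then some multiple of $p^i$ lies in the interval $[\nu_\ell(V),\nu_0(V)]$.
\end{prop}

\begin{proof}
Choose $\phi'=\psi^{p^i}$ with $d(\phi,\phi')<\ell/2p$. After perturbing $\psi$, the map $\phi'^p$ is non-degenerate. Choose $K'$ generating $\phi'$ so that $\Delta<\ell/2$ in (F3), and let $V'$ be the corresponding eigenspace. Lemma~\ref{lem:stab} gives
\[
\nu_\ell(V)\leq\nu_{2\Delta}(V)\leq\nu_\Delta(V')\leq\nu_0(V).
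\]
The map $S$ of (F4) commutes with $R$, so it preserves $V'$. By Lemma~\ref{lem:div}, $p^i$ divides $\nu_\Delta(V')$.
\end{proof}

\subsection{Almost conserved quantities}\label{sec:energy}

Let $W\subset\operatorname{int}U$ be compact submanifolds of $M$ of codimension zero, such that $U\setminus\operatorname{int}W$ is a collar. Suppose that $\omega|_U=d\theta$. Fix a compatible almost complex structure on $M$, and suppose that $U$ carries a complex volume form $\Omega$. All almost complex structures below are $C^0$-close to the fixed one. Fix also:
\begin{itemize}
\item finitely many closed $1$-forms $\xi$ on $U$;
\item a function $\chi$ supported in $\operatorname{int}U$ and equal to $1$ near $W$;
\item a Morse function $b$ on $M$ with no critical points in the collar.
\end{itemize}
A Hamiltonian $K$ is \emph{adapted} if $K=\delta b$ outside $W$, where $\delta>0$ is smaller than a constant depending only on these data. For an orbit $x$ of $K$, put
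\[
\A(x)=\int_x\chi\theta-\int_0^1(\chi K_t)(x(t))\,dt .
\]
For $x\subset W$, let $\mu(x)$ be the Conley--Zehnder index in a trivialization compatible with $\Omega$.

A \emph{chain} is a finite sequence of Floer cylinders of $K$, each traversed in either direction, in which consecutive cylinders share an orbit. We allow sphere bubbles and $s$-dependent almost complex structures. The energy of a chain is the sum of the energies, and its index is the signed sum of the indices. Two orbits are \emph{$E$-connected} if they are joined by a chain of energy at most $E$ and index $0$ or $\pm1$.

\begin{prop}\label{prop:energy}
There is a constant $C$, independent of the adapted non-degenerate Hamiltonian $K$, with the following property. If $x$ and $y$ are $E$-connected, then $|\A(x)-\A(y)|\leq CE$. If moreover $x,y\subset W$, then
\[
|\mu(x)-\mu(y)|\leq CE+1,\qquad\Big|\int_x\xi-\int_y\xi\Big|\leq CE .
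\]
\end{prop}

\begin{proof}
Let $\eta$ be one of the following closed $2$-forms on $M$: the form $d(\chi\theta)$; a form $d(\chi\xi)$; or the Chern form of a connection on $\det_\C TM$ that is trivial with respect to $\Omega$ near $W$ and flat near the critical points of $b$. Near $W$ we have $\eta=\kappa\omega$, with $\kappa=1$ in the first case and $\kappa=0$ in the others. Also, $\eta$ vanishes near the critical points of $b$ outside $W$. Hence
\[
i_{X_K}\eta+d(\kappa\chi K)=\delta\alpha ,
\]
where $\alpha$ is a $1$-form independent of $K$. Its support $Z$ is disjoint from $W$ and from the critical points of $b$.

Let $u$ be a Floer cylinder from $x$ to $y$. Since $\partial_tu=J\partial_su+X_K$,
\[
\int u^*\eta-\kappa\int_y\chi K\,dt+\kappa\int_x\chi K\,dt
=\iint\eta(\partial_su,J\partial_su)-\delta\iint\alpha(\partial_su).
\]
The first term on the right is bounded by a constant times the energy $\iint|\partial_su|^2$.

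For the second term, cover $Z$ by finitely many small coordinate balls. We require that the doubled balls miss $W$, and that on each of them one coordinate of $X_b$ is bounded away from zero. We claim that a loop $z$ meeting $Z$ satisfies
\[
\int_0^1|\dot z-X_K|\,dt\geq c\,\delta
\]
for a fixed $c>0$. If $z$ stays in the doubled ball, integrate that coordinate and use that $z$ is closed. If $z$ leaves it, then $z$ travels a definite distance in a region where $|X_K|=O(\delta)$. This proves the claim. Thus, for each $s$ such that $u(s,\cdot)$ meets $Z$,
\[
\delta\int|\alpha(\partial_su)|\,dt\leq\frac{\|\alpha\|_{C^0}}{c}\Big(\int|\partial_su|\,dt\Big)^2\leq\frac{\|\alpha\|_{C^0}}{c}\int|\partial_su|^2\,dt .
\]
So the second term is also bounded by a constant times the energy. The same holds for the integral of $\eta$ over a holomorphic sphere.

Now add these estimates along the chain. For the first two kinds of forms, apply Stokes' theorem. For the third, use that the index of the chain differs from $\mu(x)-\mu(y)$ by twice the integral of the Chern form, up to sign.
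\end{proof}

\subsection{A parity lemma}

We treat two cases together. In the \emph{symmetric case}, $K$ and the fixed almost complex structure are invariant under a symplectic involution $\rho$, and $\Sigma$ is a component of its fixed locus. In the \emph{plain case}, $\Sigma=M$. For an orbit $y\subset\Sigma$ of $K^{(p)}$, put
\[
\varepsilon(y)=\operatorname{sign}\det\big(1-d\phi^p|_{T\Sigma}\big).
\]

\begin{lem}\label{lem:parity}
Let $x$ be an orbit of $K^{(p)}$. Suppose that every orbit $y$ that is $2E$-connected to $x$ lies in $\Sigma$ and has $\varepsilon(y)=\varepsilon(x)$. Then the row and the column of $x$ in the matrix of $\partial$ are divisible by $T^E$.
\end{lem}

\begin{proof}
In the plain case this follows from (F1). In the symmetric case write $P=\bar P+P'$, where $P'\equiv0$ modulo $\m$. Let $e(y)$ be the least valuation of an entry of $\partial$ in the row or column of $y$. Let $\delta(y)$ be the least total valuation of a sequence of entries of $P'$ linking $x$ to $y$, used in either direction; thus $\delta(x)=0$. By induction along such a sequence, an orbit with $\delta(y)\leq2E$ is fixed by $\rho$ and is joined to $x$ by a chain of index $0$ and energy $\delta(y)$.

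Suppose that $e(x)<E$, and choose $y$ minimizing $e(y)+\delta(y)/2$. Then $e(y)+\delta(y)<2E$. Say that the entry $\partial_{yz}$ has valuation $e(y)$; the case of $\partial_{zy}$ is the same. Both $y$ and $z$ are $2E$-connected to $x$. So they lie in $\Sigma$, and $\bar P$ multiplies them by signs $\sigma_y,\sigma_z$. The identity $P\partial=\partial P$ gives
\[
(\sigma_y-\sigma_z)\partial_{yz}=\sum_{z'}\partial_{yz'}P'_{z'z}-\sum_{y'}P'_{yy'}\partial_{y'z}.
\]
Every term of the first sum has valuation greater than $e(y)$. If $P'_{yy'}$ has valuation $t>0$, then the choice of $y$ gives $e(y')\geq e(y)-t/2$. So the terms of the second sum also have valuation greater than $e(y)$. Hence $\sigma_y=\sigma_z$.

On the other hand, $\det(1-d\phi^p)$ has opposite signs at $y$ and $z$, while $\varepsilon(y)=\varepsilon(z)$. By (F2), $\sigma_y=-\sigma_z$. This is a contradiction.
\end{proof}

\section{Lagrangian egg-beaters}

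\subsection{Graded planes}

We recall some facts from \cite{Se}. A \emph{graded plane} at a point of $U$ is a Lagrangian plane $\Pi$ together with a real number $a$, its \emph{phase}, such that $\Omega|_\Pi$ takes values in $e^{i\pi a}\R$. The phase orients $\Pi$. Adding an integer $c$ to the phase gives $\Pi[c]$.

If $\Pi,\Pi'$ are transverse, there is a unitary frame in which $\Pi=\R^n$ and $\Pi'=\bigoplus e^{i\pi t_k}\R$ with $0<t_k<1$. Put
\[
\iota(\Pi,\Pi')=a-a'+\sum t_k\in\Z .
\]
This number is locally constant on transverse pairs, and its parity is determined by their intersection sign. Moreover,
\begin{equation}\label{eq:iota}
\iota(\Pi,\Pi')+\iota(\Pi',\Pi)=n,\qquad|\iota(\Pi,\Pi')-(a-a')|<n .
\end{equation}

Linearized flows act on graded planes and preserve $\iota$. Hence the phase increments of any two planes along a trajectory differ by at most $2n$. The mean index $\hat\mu$ of a periodic orbit is the average increment per period. It is continuous, it satisfies $|\mu-\hat\mu|\leq n$, and it equals $\mu$ for hyperbolic orbits.

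Let $Q$ be a Riemannian manifold, and let $\mathcal V$ be the vertical distribution of $T^*Q$, graded continuously. A trajectory of a Hamiltonian $G(|v|)$ with $G'>0$ projects to a geodesic $\gamma$ of length $G'$. Let $\ind\gamma$ be its number of interior conjugate points, counted with multiplicity. If the endpoints of $\gamma$ are not conjugate and $G''\neq0$, then
\begin{equation}\label{eq:radial}
\iota(d\phi_G\mathcal V,\mathcal V)=\ind\gamma+\begin{cases}n&\text{if }G''>0,\\ n-1&\text{if }G''<0.\end{cases}
\end{equation}
Indeed, the moving plane leaves $\mathcal V$ according to the fibre Hessian of $G$. This Hessian is positive on the $n-1$ directions orthogonal to $v$, and has the sign of $G''$ along $v$. Afterwards the plane meets $\mathcal V$ only at conjugate points, where it crosses positively. The same description shows that for any trajectory with $G'\geq0$, the phase of $d\phi_G\mathcal V$ exceeds that of $\mathcal V$ by $\ind\gamma$, up to an error depending only on $n$.

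\subsection{The maps}\label{sec:maps}

Let $Q_1,\dots,Q_m\subset\operatorname{int}W$ be closed Lagrangian submanifolds, not necessarily connected, with indices taken modulo $m$. We call them \emph{letters}. We assume that $Q_s$ is transverse to $Q_{s+1}$, that $\theta$ is exact on $Q_s$, and that $TQ_s$ carries a continuous phase $a_s$. The points of $Q_s\cap Q_{s\pm1}$ are the \emph{junctions} of $Q_s$.

Fix a Weinstein neighbourhood and a metric for each letter. We assume that distinct junctions of $Q_s$ are not conjugate along any geodesic. On a product of round spheres this holds if the projections of the junctions to each factor of dimension at least two are pairwise distinct and not antipodal. This can be arranged by a diffeomorphism.

Fix a smooth function $f:[0,\infty)\to[-1,0]$ such that $f(t)=t^2-1$ near $0$, $f'>0$ on $(0,1)$, $f=0$ on $[1,\infty)$, and $f''\leq-f'$ near $1$. For the last condition one may take $f(t)=-e^{-1/(1-t)}$ to the left of $1$. For large $\lambda$ and small $r$, put
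\[
F_s=\lambda f(|v|/r)\quad\text{on }T^*Q_s,
\]
extended by zero to $M$. The \emph{egg-beater} is $\phi_{F_m}\circ\dots\circ\phi_{F_1}$. It is generated by the $1$-periodic Hamiltonian $H$ that runs $F_1,\dots,F_m$ in turn. Its Hofer norm is at most $m\lambda$.

An orbit of $H^{(p)}$ consists of $mp$ steps, the $s$-th going from $z_s$ to $z_{s+1}$. This step is \emph{active} if $z_s$ lies in the neighbourhood $\{|v|<r\}$ of $Q_s$. It then projects to a geodesic $\gamma_s$ from some $q_s$ to some $q_s'$, of length
\begin{equation}\label{eq:length}
\ell_s=\frac\lambda rf'(|v|/r).
\end{equation}
An inactive step has $z_{s+1}=z_s$. A step is \emph{inner} if $|v|\leq r/2$. Let $w$ be the number of inner steps. Below, $O(1)$ denotes a quantity bounded independently of $\lambda$, $r$ and the orbit.

\begin{lem}\label{lem:rough}
Let $y\subset W$ be an orbit of $H^{(p)}$.
\begin{itemize}
\item[(i)] For small $r$, and for a constant $c$ depending only on $n$,
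\[
\Big|\hat\mu(y)-\sum_{s\ \rm active}\big(\ind\gamma_s+a_s(q'_s)-a_s(q_s)\big)\Big|\leq c\,mp .
\]
\item[(ii)] Given $\lambda$ and $\ell_0$, let $r$ be small enough. If all $\ell_s\leq\ell_0$, then $\A(y)=w\lambda+O(1)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Measure the phase increment of each active step on the vertical plane. By \eqref{eq:iota}, the vertical distribution can be graded so that, for small $r$, its phase is within $n$ of $a_s$. Now use the observation after \eqref{eq:radial}. Changing the plane between steps costs at most $2n$ each time.

(ii) Near $Q_s$, the form $\theta$ differs from $v\,dq$ by the differential of a fixed function. So an active step contributes $|v|\ell_s-F_s+O(1)$ to the action. By \eqref{eq:length}, the ratio $|v|/r$ tends to $0$ or to $1$ as $r\to0$. Accordingly, $F_s$ tends to $-\lambda$ or to $0$.
\end{proof}

\subsection{Standard orbits}

An \emph{itinerary} is a cyclic sequence $(y_s,\gamma_s,w_s)$, $s\in\Z/mp$. Here $y_s\in Q_{s-1}\cap Q_s$ with $y_s\neq y_{s+1}$, the path $\gamma_s$ is a geodesic in $Q_s$ from $y_s$ to $y_{s+1}$, and $w_s\in\{0,1\}$.

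\begin{lem}\label{lem:standard}
Fix $\lambda$ and $\ell_0$, and let $r$ be small enough. For each itinerary with geodesics of length at most $\ell_0$, there is a unique orbit of $H^{(p)}$ whose steps are active, project close to the $\gamma_s$, and are inner exactly when $w_s=1$. This \emph{standard orbit} is hyperbolic, and
\begin{equation}\label{eq:index}
\mu=\sum_s\big(\iota(T_{y_s}Q_{s-1},T_{y_s}Q_s)+\ind\gamma_s+w_s-1\big).
\end{equation}
Conversely, consider an orbit whose steps are all active and of length less than $\ell_0-1$. If each step joins points near two different junctions, then the orbit is standard.
\end{lem}

\begin{proof}
For $(q,q')$ near $(y_s,y_{s+1})$, let $\ell(q,q')>0$ be the length of the geodesic near $\gamma_s$ from $q$ to $q'$. For bounded $\ell$ and small $r$, equation \eqref{eq:length} has exactly two solutions $|v|=\varrho(\ell)$. The inner one is $\varrho=r^2\ell/2\lambda$. The outer one has $\varrho<r$ and, since $f''\leq-f'$, also $|\varrho'|\leq r/\ell$. The corresponding piece of the graph of $\phi_{F_s}$ is
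\[
\big\{\big((q,-\varrho\,\partial_q\ell),(q',\varrho\,\partial_{q'}\ell)\big)\big\}.
\]
As $r\to0$, it converges in $C^1$ to a neighbourhood of $(y_s,y_{s+1})$ in $Q_s\times Q_s$. In the limit, the conditions that consecutive steps match are transverse and have a single solution, because $Q_{s-1}$ is transverse to $Q_s$. This gives existence and uniqueness.

For the converse, note that an active step preserves $|v|$. So each $z_s$ lies near both $Q_{s-1}$ and $Q_s$, hence near a junction. By compactness, for small $r$ the projections of the steps are close to the geodesics of an itinerary, and uniqueness applies.

The graph of the linearized return map is close to $TQ_1\times TQ_0$. The latter is transverse, after complexification, to the graph of every scalar of modulus one. So the orbit is hyperbolic.

For small $r$, the $s$-th step sends any given compact set of planes transverse to $TQ_s$ close to $TQ_s$. We compute its effect on the phase. Join $TQ_{s-1}$ to $\mathcal V$ through planes transverse to $TQ_s$, and grade $\mathcal V$ accordingly. Then $\iota(\mathcal V,TQ_s)=\iota(TQ_{s-1},TQ_s)$. Both planes are sent close to the same graded plane $TQ_s[c_s]$. By \eqref{eq:iota} and \eqref{eq:radial},
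\[
n-\iota(\mathcal V,TQ_s)+c_s=\ind\gamma_s+n-1+w_s .
\]
So $c_s$ is the $s$-th summand of \eqref{eq:index}. By Brouwer's theorem, the return map has an invariant Lagrangian plane near $TQ_0$. Its phase increases by $\sum c_s$ in each period. Hence $\mu=\hat\mu=\sum c_s$.
\end{proof}

Having chosen $\lambda$ and $r$, we perturb $H$ to a $1$-periodic Hamiltonian $K$. It is the sum of $H$, $\delta b$ and a small term supported in $W$, and is chosen so that $K^{(p)}$ is adapted and non-degenerate. If the perturbation is small, every orbit of $K^{(p)}$ either lies in $W$ or is a critical point of $b$. It is close to an orbit of $H^{(p)}$, with nearly the same action and mean index. Exactly one orbit lies near each standard orbit, and we call it standard too.

\begin{rem}\label{rem:sym}
In the symmetric case, all letters will be spheres on which $\rho$ acts by reflection, with all junctions on the equators. We then choose $U$, $W$, $b$, the Weinstein neighbourhoods, the round metrics and $K$ to be $\rho$-invariant. Invariant perturbations suffice for non-degeneracy: one first treats the orbits in the fixed locus, in the tangent and normal directions, and then those in its complement, where $\rho$ acts freely.

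Let $\Sigma$ be the component of the fixed locus containing the equators. A geodesic between distinct junctions lies in the equator. By uniqueness, every standard orbit therefore lies in $\Sigma$. It is a standard orbit of the egg-beater that the equators define in $\Sigma$. So $\varepsilon$ is given by the parity of \eqref{eq:index}, computed in $\Sigma$.
\end{rem}

\section{Proofs of the main results}

\subsection{Distance to autonomous diffeomorphisms}

\begin{proof}[Proof of Theorem~\ref{thm:aut}]
Take $p=2$, $\zeta=-1$ and $m=4$. In case (b) we may assume that $n$ is even, and we work in the symmetric case. In case (a) we work in the plain case.

\medskip\noindent\emph{Step 1: the letters.}
We build $Q_1,Q_3$ from $L_0$ and $Q_2,Q_4$ from $L_1$, as graphs of small closed $1$-forms.
\begin{itemize}
\item If $L_i$ is simply connected, its two letters are the graphs of two exact forms. Their difference is the differential of a Morse function with no critical point near $L_0\cap L_1$. In case (b) the forms are $\rho$-invariant.
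\item If $L_i$ has a circle factor with angle $\vartheta$, take the four disjoint graphs of $t\,d\vartheta$ for four small values of $t$. Each of the two letters is the union of two of them.
\end{itemize}
Every copy of $L_0$ meets every copy of $L_1$ exactly once, always with the same sign, and there are no triple points. In case (b) these intersection points are fixed by $\rho$. Give each copy a product of round metrics, as in Section~\ref{sec:maps}.

Let $W\subset U$ be regular neighbourhoods of the union of all the copies. They are homotopy equivalent to a wedge of the copies and of some circles. So $\omega|_U$ has a primitive $\theta$ that is exact on each copy. There is also a form $\Omega$ for which each copy has a constant phase inducing its orientation. For each copy $Q$ and each of its circle factors, choose a closed form $\xi$ on $U$ that represents the class of that angle on $Q$ and is exact on all the other copies. For any orbit $y\subset W$ of $H^{(2)}$, the integral $\int_y\xi$ is then, up to $O(1)$, the total displacement in that angle of the active steps along $Q$.

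Let $C$ be the constant of Proposition~\ref{prop:energy}. Take $\lambda$ large and put $E=\lambda/4C$.

\medskip\noindent\emph{Step 2: a distinguished orbit.}
Choose an itinerary of eight steps, with all $w_s=1$, that is not invariant under the shift by four steps. Each letter occurs twice. For a disconnected letter, we require that each of its two components be used once, by a geodesic whose displacement in $\vartheta$ exceeds $\lambda$. Let $x$ be the corresponding standard orbit. By Lemma~\ref{lem:rough}, $\A(x)=8\lambda+O(1)$.

\medskip\noindent\emph{Step 3: the orbits connected to $x$.}
We claim that if $r$, and then the perturbation, are small enough, then every orbit $y$ that is $2E$-connected to $x$ is standard with $w=8$.

By Proposition~\ref{prop:energy}, $|\A(y)-\A(x)|\leq\lambda/2$. Hence $y\subset W$, and the other two estimates of that proposition apply as well, with $2CE=\lambda/2$. Consider the orbit of $H^{(2)}$ near $y$.

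By the estimate for $\int\xi$, this orbit has an active step on each component of each disconnected letter. The letter occurs only twice, so there is exactly one step on each component. The same estimate then shows that the displacement of this step in every circle factor is within $\lambda/2+O(1)$ of that of the corresponding step of $x$.

The estimate for $\mu$, together with Lemma~\ref{lem:rough}(i), bounds $\sum\ind\gamma_s$. It therefore bounds the lengths of the steps in the other factors. Thus all the lengths $\ell_s$ are bounded by a number independent of $r$.

For small $r$, Lemma~\ref{lem:rough}(ii) now gives $|w-8|\lambda\leq\lambda/2+O(1)$, so $w=8$. In particular all the steps are active. The junctions of $Q_s$ with $Q_{s-1}$ differ from those with $Q_{s+1}$, so Lemma~\ref{lem:standard} proves the claim.

All these orbits have the same $\varepsilon$. In case (a), conjugate points on a product of odd spheres have even multiplicity, and the parities of the terms $\iota$ in \eqref{eq:index} are fixed by the intersection signs. In case (b), the same argument applies in $\Sigma$ by Remark~\ref{rem:sym}, since the equators are odd-dimensional spheres.

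\medskip\noindent\emph{Step 4: a long bar.}
By Lemma~\ref{lem:parity}, the row and the column of $x$ vanish modulo $T^E$. So we have chain maps
\[
\Lambda_0/T^E\xrightarrow{\ j\ }CF/T^E\xrightarrow{\ \pi\ }\Lambda_0/T^E,
\]
where $j(1)=x$ and $\pi$ is the coefficient of $x$. Since $x(t+1/2)$ is a different orbit, $\pi e_\zeta j$ is multiplication by an element congruent to $1/2$ modulo $\m$. This element is a unit.

If $\nu_{E/2}(V)$ were zero, then $T^{E/2}e_\zeta$ would be null-homotopic, and so $T^{E/2}\pi e_\zeta j=0$. This is false, so $\nu_{E/2}(V)\geq1$. Choose $i$ with $2^i>\nu_0(V)$. Proposition~\ref{prop:obs} gives
\[
d(\phi_K,\Aut(M))\geq d(\phi_K,\Powers_{2^i}(M))\geq\frac E8=\frac{\lambda}{32C}.
\]
Since $\lambda$ is arbitrarily large, the theorem follows.
\end{proof}

\subsection{Two spheres with a wide range of degrees}

Now let $L_0,L_1$ be a crossing pair of spheres, and let $W\subset U$ be regular neighbourhoods of their union. These are simply connected. Both $\omega$ and $\det_\C TM$ are trivial on them, in the sense that $\theta$ and $\Omega$ exist. Every Lagrangian sphere in $W$ is exact and admits a phase.

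\begin{lem}\label{lem:spheres}
For every odd $j\geq3$ there is a graded Lagrangian sphere $L'\subset\operatorname{int}W$ that meets $L_1$ transversally in $j$ points. The degrees $\deg y=\iota(T_yL',T_yL_1)$ of these points are
\[
0,\quad2(n-1),\quad3(n-1),\quad\dots,\quad j(n-1).
\]
If the pair is symmetric, then $L'$ can be chosen so that $\rho$ acts on it by reflection and all these points lie in $\Sigma$. If moreover $n=2$, the two equators meet in $\Sigma$ with the same sign at all these points.
\end{lem}

\begin{proof}
Identify a neighbourhood of $L_0$ with $\{|v|<3\delta\}$ in the cotangent bundle of the unit round sphere, so that $L_1$ is the fibre over a point $q_0$. We use three maps.
\begin{itemize}
\item The time-$\kappa$ map $\phi_h^\kappa$ of a function $h$ equal to $|v|^2/2$ for $|v|\leq2\delta$. We require that $h|_{L_1}$ be a Morse function whose only critical points are the minimum $q_0$ and one maximum.
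\item A $C^1$-small Hamiltonian diffeomorphism $\psi$, which for $|v|\leq2\delta$ is the lift of a rotation. The rotation moves $q_0$ to a point $q_1$ at distance $\epsilon>0$.
\item The $j$-th power $\tau$ of the Dehn twist. Away from $L_0$ it is the time-one map of $g(|v|)$, where $g'=j\pi$ near $0$, $g'=0$ for $|v|\geq\delta$, and $g''<0$ wherever $0<g'<j\pi$.
\end{itemize}
Choose $\kappa$ small, and then $\psi$ much closer to the identity. Put $L'=\tau\psi\phi_h^\kappa(L_1)$. Transporting the phase of $L_1$ along these flows grades the complement of one point in $L'$. This complement is connected, so the grading extends to $L'$.

Outside $\{|v|\leq\delta\}$ there is exactly one intersection point, near the maximum of $h|_{L_1}$. Its degree is the number of positive eigenvalues of the Hessian there, which is $0$.

In $\{0<|v|\leq\delta\}$, the sphere $L'$ is the image of the fibre over $q_1$ under the time-one map of $G=g+\kappa|v|^2/2$. So the intersection points correspond to geodesics from $q_1$ to $q_0$ of length $G'(|v|)$. The geodesics from $q_1$ to $q_0$ have lengths $\epsilon$ and $2\pi i\pm\epsilon$, $i\geq1$. We have $\epsilon<G'<(j+1)\pi-\epsilon$. For $1\leq i\leq(j-1)/2$, the function $G'$ takes each of the values $2\pi i\pm\epsilon$ exactly once, and $G''<0$ there. These $j-1$ geodesics have indices $k(n-1)$, $k=1,\dots,j-1$. By \eqref{eq:radial}, the corresponding degrees are $(k+1)(n-1)$. Finally, $L'$ meets $L_0$ only at the antipode of $q_1$, which is not in $L_1$.

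For a symmetric pair, make all the choices invariant, with $q_1$ on the equator. The intersection points then lie in $\Sigma$. If $n=2$, the same computation inside the surface $\Sigma$ gives degree $0$ at every point. So all the signs agree.
\end{proof}

\subsection{Distance to $k$-th powers}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
It suffices to treat a prime $k=p$. We work in the plain case if $n\geq3$, and in the symmetric case if $n=2$. Take $m=2$, $Q_1=L_1$ and $Q_2=L'$, with round metrics. The odd number $j$ will be large in terms of $n$ and $p$. Put
\[
D=j(n-1),\qquad\mu_0=p(n-2-D).
\]
We use the graded complex of contractible orbits. Since $U$ is simply connected, the index defined by $\Omega$ is the degree in this complex. We call $\mu-\mu_0$ the \emph{level} of an orbit.

\medskip\noindent\emph{Step 1: the levels of standard orbits.}
Denote by $y_i$ the junctions where an itinerary passes from $L'$ to $L_1$, and by $y'_i$ those where it passes back. By \eqref{eq:iota} and \eqref{eq:index}, the level is
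\begin{equation}\label{eq:level}
\sum_{i=1}^p\deg y_i+\sum_{i=1}^p(D-\deg y_i')+\sum_s\ind\gamma_s+w .
\end{equation}
All the terms are non-negative, and all except $w$ are multiples of $n-1$. Two distinct non-antipodal points of a round sphere are joined by exactly one geodesic of each index $0,n-1,2(n-1),\dots$

\medskip\noindent\emph{Step 2: all orbits of level at most $3$ are standard.}
Let $y$ be an orbit of $H^{(p)}$ with $\hat\mu(y)\leq\mu_0+n+4$. For large $j$ this bound is negative, so $y$ has an active step. Then $y$ stays in the union of the $r$-neighbourhoods of the two letters.

Label each active step by its letter. Label each inactive step by the other letter, in whose neighbourhood it lies. In Lemma~\ref{lem:rough}(i), the phase terms cancel wherever the label does not change. A change of label takes place near a junction. By \eqref{eq:iota}, it contributes plus or minus the degree of that junction, up to an error at most $n+1$. Suppose there are $2t$ changes, near junctions $y_i,y'_i$ named as in Step~1. Then $t\leq p$, and
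\[
\hat\mu(y)\geq\sum_s\ind\gamma_s+\sum_{i=1}^t(\deg y_i-\deg y_i')-c'p ,
\]
where $c'$ depends only on $n$. Combining this with the upper bound for $\hat\mu(y)$ gives
\[
(p-t)D+\sum_s\ind\gamma_s+\sum_{i=1}^t\deg y_i+\sum_{i=1}^t(D-\deg y_i')\leq c''p ,
\]
where again $c''$ depends only on $n$.

Fix $j$ so large that $D>2c''p$ and $\mu_0+4<-2n$. Then $t=p$. So the labels alternate, and since one step is active, all of them are. Also $\deg y_i<D/2<\deg y'_{i'}$ for all $i,i'$, so each step joins different junctions. The lengths are bounded because the indices are. By Lemma~\ref{lem:standard}, $y$ is standard when $r$ is small.

After a small perturbation, therefore, the generators of level at most $3$ are exactly the standard orbits for which \eqref{eq:level} is at most $3$.

\medskip\noindent\emph{Step 3: there are no short differentials.}
Take $\lambda$ large and put $E=\lambda/4C$. Let $x$ have level at most $2$, and let $y$ be $2E$-connected to $x$. Since $c_1$ vanishes on $\pi_2(M)$, the levels of $x$ and $y$ differ by at most one. So $y$ is standard. By Proposition~\ref{prop:energy} and Lemma~\ref{lem:rough}(ii), $x$ and $y$ have the same $w$.

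If $n\geq3$, their levels are congruent modulo $n-1\geq2$, hence equal, and so $\varepsilon(y)=\varepsilon(x)$. If $n=2$, we compute \eqref{eq:index} in the surface $\Sigma$. There the geodesics have no conjugate points and all the junctions have the same sign. So again $\varepsilon(y)=\varepsilon(x)$. By Lemma~\ref{lem:parity}, the differential into the levels $0,1,2$ is divisible by $T^E$.

\medskip\noindent\emph{Step 4: counting bars.}
Let $\mathsf r_i$ be the rank of $e_\zeta CF$ at level $i$. It is the multiplicity of $\zeta$ as an eigenvalue of $\bar R$ at that level. Let $\mathsf b_i$ be the rank of the module of cycles in $e_\zeta CF$ at level $i$, and let $V_i$ be the homology there. By Step~3, for $i\leq2$ the module $V_i$ has exactly $\mathsf b_i$ bars, each of length at least $E$. The homology is torsion in these degrees, so
\[
\mathsf r_i=\mathsf b_i+\mathsf b_{i-1},\qquad\mathsf b_{-1}=0 .
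\]
We show that one of $\mathsf r_0,\mathsf r_1,\mathsf r_2$ is prime to $p$. The same then holds for one of $\mathsf b_0,\mathsf b_1,\mathsf b_2$.

At level $0$ there is a single orbit. It is the $p$-th iterate of an orbit $z$ of index $n-2-D$, and this index is odd because $j$ is odd. If $p=2$, then (F2) shows that $\bar R=-1$ at level $0$. Thus $\mathsf r_0=1$.

Let $p$ be odd. An itinerary invariant under the rotation has level divisible by $p$. So $\Z/p$ permutes the orbits of levels $1$ and $2$ freely, and $\mathsf r_i$ is the number of orbits of level $i$ divided by $p$, for $i=1,2$.

If $n\geq3$, an orbit of level $1$ is obtained from the orbit of level $0$ by making one of its $2p$ steps inner. Hence $\mathsf r_1=2$.

If $n=2$, then by \eqref{eq:level} the numbers of orbits of low level are the coefficients of $\Phi(t)^p$, where
\[
\Phi(t)=(1+t^2+\cdots)\cdot\frac1{1-t}\cdot\frac1{(1-t)^2}\cdot(1+t)^2=1+5t+14t^2+\cdots .
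\]
The four factors record the choices, within one period, of $y_i$, of $y_i'$, of the two geodesics, and of the two numbers $w_s$. So $\mathsf r_1=5$, which is prime to $p$ unless $p=5$. For $p=5$ we get $\mathsf r_2=14+2\cdot25=64$.

Choose $i\leq2$ with $p\nmid\mathsf b_i$. Then $\nu_{E/2}(V_i)=\nu_0(V_i)=\mathsf b_i$, and Proposition~\ref{prop:obs} gives
\[
d(\phi_K,\Powers_p(M))\geq\frac E{4p}=\frac\lambda{16pC}.\qedhere
\]
\end{proof}

\subsection{Crossing pairs in algebraic manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
We begin with two affine models. Suppose that a polynomial $P(z_0,\dots,z_n)$ is real on both of the Lagrangian subspaces $\R^{n+1}$ and $\R\times i\R^n$ of $\C^{n+1}$. Then the regular parts of its zero sets in these subspaces are Lagrangian in $\{P=0\}$.

The first model is
\[
P_1=z_0^3-z_0-z_1^2-\dots-z_n^2 .
\]
Its zero set contains a sphere in $\R^{n+1}$ lying over $z_0\in[-1,0]$, and a sphere in $\R\times i\R^n$ lying over $z_0\in[0,1]$. They meet only at the origin, where their tangent spaces are $\R^n$ and $i\R^n$. So they form a crossing pair, which is symmetric under $z_n\mapsto-z_n$.

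The second model has degree $9$. For small $\epsilon>0$, put
\[
P_2=g^3-\epsilon^2g-z_2^2-\dots-z_n^2,\qquad g=z_1^2-z_0^3+z_0 .
\]
In the plane $\R^2$ of the variables $(z_0,z_1)$, the curve $g=0$ has an oval over $[-1,0]$. The set $\{-\epsilon\leq g\leq0\}$ has an annular component along this oval. The zero set of $P_2$ in $\R^{n+1}$ over this annulus is a smooth copy of $S^1\times S^{n-1}$. Likewise, in $\R\times i\R$ the curve $g=0$ has an oval over $[0,1]$. The annular component of $\{0\leq g\leq\epsilon\}$ along it gives a copy of $S^1\times S^{n-1}$ in $\R\times i\R^n$. At a common point we have $z_1=\dots=z_n=0$ and $g=0$, so $z_0\in\{-1,0\}\cap\{0,1\}$. Thus the two copies meet only at the origin, transversally as before. For even $n$ they form a crossing pair of type (a).

\medskip
(iii) We implant these models by rescaling, as in \cite{Ga}. Since $\mathcal L$ is very ample, there are local coordinates $z_i=s_i/s$ centred at a point of $Y$, where $s_i,s$ are sections of $\mathcal L$. We may take them to be unitary at that point. If $\deg P\leq d$, then $s^dP(z/t)$ is a section of $\mathcal L^d$. In the coordinates $z/t$, the K\"ahler form multiplied by $t^{-2}$ converges on compact sets to the standard form as $t\to0$.

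Take $t$ small, and perturb the section slightly so that its divisor is smooth. By Moser's argument, a neighbourhood of the model pair embeds symplectically into this divisor, up to scaling. The smooth members of $|\mathcal L^d|$ form a connected family, so they are all symplectomorphic, again by Moser's argument. Thus $M$ contains a crossing pair of spheres if $d\geq3$, and a crossing pair of copies of $S^1\times S^{n-1}$ if $d\geq9$. Now apply Theorems~\ref{thm:aut}(a) and~\ref{thm:powers}.

\medskip
(i) Carry out this construction with $P_1$ in $Y=\C P^{n+1}$, using only polynomials that are even in $z_n$. A generic such polynomial defines a smooth hypersurface. This follows from Bertini's theorem, except when $d$ is odd, where the system has one base point. At that point smoothness is ensured by the terms $z_n^{d-1}\cdot(\text{linear form})$. Moser's argument can be run equivariantly. So $M$ contains a symmetric crossing pair of spheres, and Theorem~\ref{thm:aut}(b) applies. If $d=n+2$, then $c_1(M)=0$, and Theorem~\ref{thm:powers} applies.

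\medskip
(ii) After scaling, $[\omega]$ is a primitive polarization of some degree $2e$. The moduli space of polarized K3 surfaces of a given degree is connected. So, by Moser's argument, it suffices to exhibit one example in each degree.

For $e=1$, take the double planes $y^2=B(x,t)$ with $\deg B\leq6$. They lie in the toric threefold obtained by compactifying the bundle $\mathcal O(3)$ over $\C P^2$. Every K\"ahler class of this threefold restricts to a multiple of the polarization.

For $e\geq2$, take the Weierstrass surfaces
\[
\alpha y^2=\beta x^3+A(t)x+B(t),\qquad\deg A\leq8,\quad\deg B\leq12,
\]
in the toric threefold $\mathbb P(\mathcal O\oplus\mathcal O(4)\oplus\mathcal O(6))$ over $\C P^1$. Let $\Gamma$ be the class of the section and $F$ that of the fibre. The nef cone of the threefold is spanned by two classes that restrict to $F$ and $3\Gamma+6F$. So $\Gamma+(e+1)F$ is the restriction of a K\"ahler class. It is primitive and has square $2e$.

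In both cases choose a torus-invariant K\"ahler form on the threefold. It is invariant under $y\mapsto-y$ and diagonal at the point $x=t=y=0$. Let $z_0,z_1,z_2$ be multiples of $x,t,y$ that are unitary at this point. Every rescaling of $P_1(z)=0$ belongs to the given family of equations. The generic member of the family is a smooth K3 surface invariant under $y\mapsto-y$. As in (i), we obtain a symmetric crossing pair of spheres, and Theorem~\ref{thm:powers} applies.
\end{proof}

\end{document}
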